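# Cores, closed geodesics and resonances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a convex cocompact hyperbolic 3-manifold of infinite volume is determined, up to finitely many possibilities, by its resonances or by its complex length spectrum. No restriction is placed on the topology. For the real length spectrum we reach the same conclusion among geometrically finite manifolds of bounded Euler characteristic, including handlebodies. The main tool is a core of uniformly bounded size which meets every closed geodesic.

## 1. Introduction

McKean [17] proved that only finitely many closed hyperbolic surfaces can share a Laplace spectrum. In infinite volume the eigenvalues are replaced by *resonances*, the poles of the meromorphically continued resolvent. Borthwick, Judge and Perry [2] showed that these determine a geometrically finite hyperbolic surface of infinite area up to finitely many possibilities.

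In dimension three there are new obstacles. The Euler characteristic no longer restricts a manifold to finitely many topological types. Moreover, when the boundary is compressible, a sequence of manifolds can diverge by stretching 1-handles, without any closed geodesic becoming short. In this paper we overcome both difficulties.

Unless stated otherwise, our hyperbolic 3-manifolds are orientable, have infinite volume, and have nonelementary fundamental group. The *length spectrum* of $N$ is the list of lengths of its oriented primitive closed geodesics, with multiplicity. The *complex length spectrum* records their rotation angles as well. The strongest previous finiteness result known to us is the following, which extends work of Kim [15] on manifolds with incompressible boundary.

**Theorem** (Courtois–Kim [8]). *Let $M$ be a compact hyperbolizable 3-manifold with no handlebody factor. Only finitely many convex cocompact hyperbolic 3-manifolds homotopy equivalent to $M$ have a given length spectrum.*

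This fixes the homotopy type in advance and excludes Schottky groups. Our main theorem has no topological hypothesis.

**Theorem 1.1.** *Let $N$ be a convex cocompact hyperbolic 3-manifold. Up to isometry, only finitely many convex cocompact hyperbolic 3-manifolds have the same resonances as $N$, counted with multiplicity. The same holds with the complex length spectrum, or the Selberg zeta function, in place of the resonances.*

Finiteness cannot be improved to uniqueness, by examples of Brooks, Gornet and Perry [5].

For real lengths we need only a bound on the Euler characteristic, and we may allow cusps. Let $\delta(N)$ denote the critical exponent of $N$.

**Theorem 1.2.** *Let $N$ be a geometrically finite hyperbolic 3-manifold and let $\chi_0>0$. Up to isometry, only finitely many geometrically finite $N'$ with $|\chi(N')|\le\chi_0$ have the same length spectrum as $N$.*

*Moreover, there exists $L$ such that only finitely many geometrically finite $N'$ with $|\chi(N')|\le\chi_0$ and $\delta(N')\le\delta(N)$ have the same length spectrum as $N$ in the interval $(0,L]$.*

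In particular, the theorem of Courtois and Kim holds for every $M$. For small critical exponent the bound on $\chi$ is unnecessary.

**Corollary 1.3.** *If $N$ is convex cocompact and $\delta(N)<1$, then, up to isometry, only finitely many convex cocompact hyperbolic 3-manifolds have the same length spectrum as $N$.*

We do not know whether the bound on $\chi$ can be removed for real lengths when $\delta(N)\ge1$, and we do not treat resonances in the presence of cusps.

### Uniform cores

Our method has a parallel in the work of Brock, Bromberg, Canary and Minsky [4] on skinning maps, from which we take the notion of a uniform core. They cut a divergent sequence of hyperbolic 3-manifolds into boundedly many pieces of bounded size, each of which converges in a geometric limit. They then show that every relevant closed geodesic crosses one of the pieces, and a count of these geodesics controls the geometry at infinity.

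Their cores come from the characteristic submanifold of a fixed manifold with incompressible boundary, so are not available here. We build a substitute from the ideal triangles spanned by the limit set.

**Theorem 3.1.** *Given a bound on $|\chi(N)|$, an upper bound less than $2$ on $\delta(N)$, and a positive lower bound on the lengths of closed geodesics, a geometrically finite manifold $N$ contains boundedly many balls of bounded radius whose union meets every closed geodesic.*

The convex core may have arbitrarily large diameter under these hypotheses, and the balls may be far apart.

**Summary of the proof of Theorem 1.1.** The resonances determine the Selberg zeta function, and its order of vanishing at $0$ bounds $|\chi|$. So, given a sequence of manifolds $N_n=\mathbb H^3/\Gamma_n$ with the same resonances, Theorem 3.1 applies uniformly.

We take a geometric limit at each ball. Every closed geodesic crosses one of the balls, and the growth of the number of geodesics is prescribed. Hence one limit group $\Gamma_\infty$ has critical exponent at least $\delta(N_n)$. This group is geometrically finite. Since lengths take values in a fixed discrete set, $\Gamma_n$ eventually contains an exact conjugate of $\Gamma_\infty$. Comparing critical exponents shows that this conjugate has finite index, which leaves finitely many possibilities for $\Gamma_n$.

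**Relationship to earlier proofs.** Combining compactness with the rigidity of marked lengths is the classical strategy, and is followed in [8, 15, 17]. Extracting the Euler characteristic from the zeta function follows [2]. The new point is that we never prove that the groups $\Gamma_n$ converge algebraically, only that one piece of them does. The critical exponent then shows that this piece is essentially everything.

## 2. Background

### 2.1. Hyperbolic 3-manifolds

Let $N=\mathbb H^3/\Gamma$. We write $CH(\Gamma)$ for the convex hull of the limit set and $C(N)=CH(\Gamma)/\Gamma$ for the convex core. The group $\Gamma$ is *geometrically finite* if the unit neighborhood of $C(N)$ has finite volume, and is then finitely presented (see [3]). It is *convex cocompact* if $C(N)$ is compact. Comparing volumes gives the following standard fact.

$(*)$ *A geometrically finite group has finite index in any discrete group which contains it and has the same limit set.*

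If $N$ is geometrically finite, then $\chi(N)\le-1$, and $\partial C(N)$ is the image of a hyperbolic surface of area $4\pi|\chi(N)|$ under a 1-Lipschitz map [10]. This includes the case where $C(N)$ is two-dimensional and equal to its own frontier. Thus
$$\operatorname{area}(\partial C(N))\le4\pi|\chi(N)|.\tag{2.1}$$

The next criterion does not assume finite generation.

**Theorem 2.1** (Bonahon [1], Kapovich–Liu [13]). *Let $\Gamma$ be a nonelementary torsion-free Kleinian group. If some compact subset of $\mathbb H^3/\Gamma$ meets every closed geodesic, then $\Gamma$ is geometrically finite.*

The *$\epsilon$-thin part* of $N$ is the set of points which lie on a homotopically nontrivial loop of length less than $\epsilon$. Suppose that $\epsilon$ is less than the Margulis constant and that no closed geodesic is shorter than $\epsilon$. Then the preimage of the thin part in $\mathbb H^3$ is a disjoint union of open horoballs.

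### 2.2. Critical exponents

Fix $o\in\mathbb H^3$. The critical exponent is
$$\delta(N)=\delta(\Gamma)=\limsup_{T\to\infty}\frac1T\log\#\{g\in\Gamma: d(o,go)\le T\}.$$
Let $\mathcal P(N)$ be the set of oriented primitive closed geodesics, and let $\pi_N(L)$ count those of length at most $L$. We write $\ell(g)$ for the translation length of an isometry $g$.

**Theorem 2.2.** *Let $N=\mathbb H^3/\Gamma$ be geometrically finite.*

1. (Sullivan [20], Roblin [19]) *We have $0<\delta(N)<2$ and $\lim_{L\to\infty}\frac1L\log\pi_N(L)=\delta(N)$.*
2. (Dal'Bo–Otal–Peigné [9]) *If $\Gamma'\subset\Gamma$ is a geometrically finite subgroup whose limit set is a proper subset of that of $\Gamma$, then $\delta(\Gamma')<\delta(\Gamma)$.*
3. (Canary [7], Sullivan [21]) *There is a universal constant $K$ such that, if $\delta(N)\le\delta_0$ and $1\le\delta_0<2$, then*
$$\operatorname{vol}(C(N))\le\frac{K|\chi(N)|}{\delta_0(2-\delta_0)}.$$

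Part (2) is proved in [9] for subgroups of divergence type, and geometrically finite groups are of this type [20]. Part (3) combines two facts about the bottom $\lambda_0$ of the spectrum. Canary shows that $\lambda_0\operatorname{vol}(C(N))\le K|\chi(N)|$. By [21], $\lambda_0=\delta(2-\delta)$ if $\delta\ge1$, and $\lambda_0=1$ otherwise.

### 2.3. Geometric limits

Suppose that $\{\Gamma_n\}$ is a sequence of torsion-free Kleinian groups whose nontrivial elements all move $o$ by at least $\eta>0$. A subsequence converges *geometrically*, that is, as closed subsets of $\mathrm{PSL}(2,\mathbb C)$, to a torsion-free discrete group $\Gamma_\infty$, which may be elementary. If $g_n\ne h_n$ are convergent sequences of elements of $\Gamma_n$, their limits are distinct, since $d(g_no,h_no)\ge\eta$.

If $\Gamma_\infty$ is finitely presented, then for large $n$ there are homomorphisms
$$\rho_n:\Gamma_\infty\to\Gamma_n\quad\text{with}\quad\rho_n(g)\to g\ \text{ for all } g\in\Gamma_\infty.\tag{2.2}$$
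To see this, approximate each generator by elements of $\Gamma_n$. The relators then converge to the identity, so are eventually trivial.

### 2.4. The zeta function and resonances

Let $N$ be convex cocompact, and let $\lambda(\gamma)=\ell(\gamma)+i\theta(\gamma)$ be the complex length of $\gamma\in\mathcal P(N)$. The Selberg zeta function is defined for $\operatorname{Re}s>\delta(N)$ by
$$\log Z_N(s)=-\sum_{\gamma\in\mathcal P(N)}\sum_{j\ge1}\frac1j\,\frac{e^{-sj\ell(\gamma)}}{|1-e^{-j\lambda(\gamma)}|^2}.\tag{2.3}$$
Its logarithmic derivative is the Laplace transform of the atomic measure
$$\mu_N=\sum_{\gamma\in\mathcal P(N)}\sum_{j\ge1}\frac{\ell(\gamma)}{|1-e^{-j\lambda(\gamma)}|^2}\,[\,j\ell(\gamma)\,],$$
where $[t]$ is the unit mass at $t$. So $Z_N$ and $\mu_N$ determine one another.

The resolvent $(\Delta-s(2-s))^{-1}$ continues meromorphically to $\mathbb C$ (see [12, 16]). Let $m(s)\ge0$ be the multiplicity of $s$ as a resonance.

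**Theorem 2.3** (Patterson–Perry [18], Bunke–Olbrich [6]; see [11] for this form). *The function $Z_N$ continues meromorphically to $\mathbb C$. For each integer $j\ge0$, its order of vanishing at $-j$ is*
$$m(-j)+d_{j+1}-(j+1)^2\chi(N),$$
*where $d_{j+1}\ge0$ is the dimension of the kernel of a conformally covariant operator on the conformal boundary.*

We use only the consequence
$$|\chi(N)|\le\operatorname{ord}_{s=0}Z_N.\tag{2.4}$$

**Theorem 2.4** (Guillarmou–Naud [11]). *The sum $\sum_s m(s)e^{st}$ defines a distribution on $t>0$, which differs from $\mu_N$ by a smooth function.*

## 3. Uniform cores

We now give the precise form of our core theorem.

**Theorem 3.1.** *Given $\chi_0>0$, $\delta_0<2$ and $\epsilon>0$, there exist $k$, $D$ and $\eta>0$ with the following property. Suppose that $N$ is geometrically finite, $|\chi(N)|\le\chi_0$, $\delta(N)\le\delta_0$, and no closed geodesic in $N$ is shorter than $\epsilon$. Then there is a set $X\subset N$ of at most $k$ points such that*

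1. *no point of $X$ lies in the $\eta$-thin part, and*
2. *every closed geodesic in $N$ passes within distance $D$ of $X$.*

Call $p\in\mathbb H^3$ a *branch point* if it is the center of an ideal triangle with vertices in the limit set. Recall that the inradius of an ideal triangle is $r_0=\frac12\log3$. We will see that every closed geodesic passes near a branch point, and that each branch point accounts for a definite amount of the convex core or of its boundary. The middle of a long thin 1-handle contains no branch points, which is why such handles cause no trouble.

We may assume that $\delta_0\ge1$ and that $\epsilon$ is less than the Margulis constant.

**Lemma 3.2.** *There exists $D_0=D_0(\epsilon)$ such that the axis of every loxodromic element of $\Gamma$ contains a point $x$ which projects outside the $\epsilon$-thin part and lies within $D_0$ of a branch point.*

*Proof.* Let $A$ be the axis. Suppose first that $A$ misses the preimage of the thin part. Its endpoints and any third limit point span a triangle whose center is at distance $r_0$ from $A$, and we are done.

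Otherwise $A$ enters one of the horoballs. In the upper half-space model, normalize this horoball to consist of the points of height greater than $1$. Then $\Gamma$ contains a translation $z\mapsto z+\tau$ with $|\tau|=2\sinh(\epsilon/2)$.

In a discrete group, a parabolic and a loxodromic element have no common fixed point. So $A$ is a semicircle, of radius $R>1$. Let $x$ be a point of $A$ at height $1$, and let $a$ be the nearer endpoint of $A$. The horizontal distance from $x$ to $a$ is $R-\sqrt{R^2-1}\le1$.

The points $a$, $a+\tau$ and $\infty$ lie in the limit set. The center of the triangle they span lies above $a+\tau/2$, at height $\sqrt3|\tau|/2$. Its distance from $x$ is therefore bounded in terms of $\epsilon$. Finally, $x$ lies on the boundary of the horoball, so it projects outside the thin part. ∎

**Lemma 3.3.** *For each $r\in(0,r_0]$ there exists $c(r)>0$ such that, if $p$ is a branch point and $B$ is the open ball of radius $r$ about $p$, then*
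$$\operatorname{vol}(CH(\Gamma)\cap B)+\operatorname{area}(\partial CH(\Gamma)\cap B)\ge c(r).$$

*Proof.* The triangle centered at $p$ lies in $CH(\Gamma)$. It contains the open totally geodesic disk $U$ of radius $r/2$ about $p$. Let $a$ be the area of $U$. At each $q\in U$ erect a normal segment of length $r/2$, always on the same side. These segments lie in $B$.

Let $E\subset U$ consist of the points whose segment misses $\partial CH(\Gamma)$. Such a segment lies in $CH(\Gamma)$. So if $E$ has area at least $a/2$, then $\operatorname{vol}(CH(\Gamma)\cap B)\ge ar/4$.

Otherwise, consider orthogonal projection to the plane of $U$. It is 1-Lipschitz, and the image of $\partial CH(\Gamma)\cap B$ contains $U\smallsetminus E$. Hence $\partial CH(\Gamma)\cap B$ has area at least $a/2$. In both cases we may take $c(r)=ar/4$. ∎

*Proof of Theorem 3.1.* Let $Y\subset N$ be the set of projections of branch points which lie within $D_0$ of the complement of the $\epsilon$-thin part. Define $\eta$ by
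$$\sinh(\eta/2)=e^{-D_0}\sinh(\epsilon/2).$$
A point of $Y$ lies at depth at most $D_0$ in any component of the $\epsilon$-thin part. These components are cusps, so $Y$ misses the $\eta$-thin part.

Let $r=\min\{\eta/2,r_0\}$, and let $X$ be a maximal $2r$-separated subset of $Y$. The balls of radius $r$ about the points of $X$ are embedded and disjoint. Lemma 3.3, Theorem 2.2(3) and (2.1) give
$$c(r)\,\#X\le\frac{K\chi_0}{\delta_0(2-\delta_0)}+4\pi\chi_0,$$
which supplies the bound $k$.

By Lemma 3.2, every closed geodesic passes within $D_0$ of $Y$. It therefore passes within $D=D_0+2r$ of $X$. ∎

## 4. Limits of the cores

In this section we study sequences whose length spectra are controlled on larger and larger intervals.

**Definition 4.1.** A sequence $\{N_n=\mathbb H^3/\Gamma_n\}$ of geometrically finite manifolds is *controlled with exponent $\delta\in(0,2)$* if there exist

- a constant $\chi_0$,
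- a set $S\subset(0,\infty)$ with finitely many points in each bounded interval, and
- a function $p$ with $\limsup_{L\to\infty}\frac1L\log p(L)\ge\delta$,

such that:

1. $|\chi(N_n)|\le\chi_0$ and $\delta(N_n)\le\delta$ for all $n$;
2. for each $L$ and all sufficiently large $n$, the length of every closed geodesic of $N_n$ of length at most $L$ lies in $S$;
3. for each $L$ and all sufficiently large $n$, we have $\pi_{N_n}(L)\ge p(L)$.

After discarding finitely many terms, (2) implies that no closed geodesic is shorter than $\epsilon=\min S$. So Theorem 3.1 applies with constants independent of $n$.

### 4.1. The dominant piece

**Proposition 4.2.** *Let $\{N_n\}$ be controlled with exponent $\delta$. After passing to a subsequence and conjugating, the groups $\Gamma_n$ converge geometrically, as in Section 2.3, to a nonelementary geometrically finite group $\Gamma_\infty$ with $\delta(\Gamma_\infty)\ge\delta$.*

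*Proof.* Let $X_n=\{x_n^1,\dots,x_n^k\}$ be given by Theorem 3.1, with repetitions if necessary. Let $\Gamma_n^i$ be a conjugate of $\Gamma_n$ for which $o$ projects to $x_n^i$. Pass to a subsequence so that each $\{\Gamma_n^i\}$ converges geometrically to a group $\Gamma^i$, and each sequence of distances $d(x_n^i,x_n^j)$ converges in $[0,\infty]$.

*Step 1: Counting.* Let $\nu^i(T)$ be the number of loxodromic elements of $\Gamma^i$ which move $o$ by at most $T$. Define $\nu_n^i(T)$ in the same way for $\Gamma_n^i$.

For fixed $T$ we have $\nu_n^i(T)\le\nu^i(T)$ when $n$ is large. Indeed, the elements counted by $\nu_n^i(T)$ lie in a compact set, and distinct ones have distinct limits. The limits are loxodromic because all the translation lengths are at least $\epsilon$.

Each $\gamma\in\mathcal P(N_n)$ of length at most $L$ passes within $D$ of some $x_n^i$. It is therefore represented by a loxodromic element of $\Gamma_n^i$ which moves $o$ by at most $L+2D$. Distinct geodesics give distinct elements. Taking $n$ large, we obtain
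$$p(L)\le\sum_{i=1}^k\nu^i(L+2D)\qquad\text{for every } L.$$
Hence $\limsup\frac1T\log\nu^i(T)\ge\delta$ for some $i$. Fix this $i$, replace $\Gamma_n$ by $\Gamma_n^i$, and set $\Gamma_\infty=\Gamma^i$.

Then $\delta(\Gamma_\infty)\ge\delta$. A torsion-free elementary Kleinian group which contains a loxodromic element is cyclic, and then $\nu^i$ would grow linearly. So $\Gamma_\infty$ is nonelementary.

*Step 2: Geometric finiteness.* Choose $R$ larger than all the finite limits $\lim_n d(x_n^i,x_n^j)$. Let $g\in\Gamma_\infty$ be loxodromic, and choose $g_n\in\Gamma_n$ converging to $g$.

The closed geodesic $\gamma_n$ of $g_n$ has bounded length and lies at bounded distance from $x_n^i$. After passing to a subsequence, it passes within $D$ of $x_n^j$ for a fixed $j$. Then $d(x_n^i,x_n^j)$ is bounded, so is eventually less than $R$. Thus $\gamma_n$ passes within $R+D$ of $x_n^i$.

Choose $h_n\in\Gamma_n$ so that $h_no$ lies within $R+D$ of the axis of $g_n$. Multiplying $h_n$ on the left by a power of $g_n$, we may assume that $h_no$ stays bounded. A subsequence of $\{h_n\}$ then converges to some $h\in\Gamma_\infty$, and $ho$ lies within $R+D$ of the axis of $g$.

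So every closed geodesic of $\mathbb H^3/\Gamma_\infty$ meets the closed ball of radius $R+D$ about the image of $o$. Theorem 2.1 completes the proof. ∎

### 4.2. Rigidity of the limit

We next show that the approximations (2.2) are exact. We identify $\mathrm{PSL}(2,\mathbb C)$ with $\mathrm{SO}^+(3,1)$, acting on $\mathbb R^{3,1}$. An element $g$ then has eigenvalues $e^{\pm\ell(g)}$ and $e^{\pm i\theta}$ for some real $\theta$, where $\ell(g)=0$ unless $g$ is loxodromic.

The following form of marked length rigidity is well known (compare [14]). We include a proof, since we need it for Fuchsian groups as well.

**Lemma 4.3.** *Let $\Theta$ be a nonelementary torsion-free Kleinian group, and let $\rho:\Theta\to\mathrm{PSL}(2,\mathbb C)$ have discrete nonelementary image. If $\ell(\rho(g))=\ell(g)$ for every loxodromic $g\in\Theta$, then $\rho$ is conjugation by an isometry of $\mathbb H^3$.*

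*Proof.* Fix a loxodromic $a\in\Theta$. Let $v$ and $w$ be future-pointing null eigenvectors of $a$, with eigenvalues $e^{\ell(a)}$ and $e^{-\ell(a)}$, normalized so that $\langle v,w\rangle=-1$. Define $v'$ and $w'$ similarly for $\rho(a)$.

For $g\in\Theta$, the matrices $e^{-n\ell(a)}a^ng$ converge to the map $x\mapsto-\langle gx,w\rangle v$. Taking spectral radii gives
$$e^{\ell(a^ng)-n\ell(a)}\longrightarrow-\langle gv,w\rangle.$$
This limit is positive. If it were not, $g$ would take one fixed point of $a$ to the other. By discreteness it would then interchange them, and so have order two.

Hence $a^ng$ is loxodromic for large $n$. The same limit for $\rho$ now gives $\langle gv,w\rangle=\langle\rho(g)v',w'\rangle$. Therefore
$$\langle gv,hw\rangle=\langle\rho(g)v',\rho(h)w'\rangle\qquad\text{for all } g,h\in\Theta.\tag{4.1}$$

Let $W$ be the span of the null lines which represent the limit set of $\Theta$. It has signature $(2,1)$ or $(3,1)$. Since orbits in the limit set are dense, each of $\Theta v$ and $\Theta w$ spans $W$. The same holds for the corresponding space $W'$ of $\rho(\Theta)$. By (4.1) and nondegeneracy, the rule $T(gv)=\rho(g)v'$ defines a linear isomorphism $T:W\to W'$ which intertwines the two actions.

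Write $\langle Tx,Ty\rangle=\langle Ax,y\rangle$ with $A\in\operatorname{End}(W)$. Then $A$ commutes with $\Theta$, so it preserves the eigenline $\mathbb Rv$ of $a$. As $\Theta v$ spans $W$, it follows that $A$ is a scalar. This scalar is positive, since $W$ and $W'$ have the same signature.

After rescaling, $T$ extends to an isometry of $\mathbb R^{3,1}$ which preserves the future cone. The maps $TgT^{-1}$ and $\rho(g)$ agree on $W'$ and have determinant one. Since $W'^\perp$ has dimension at most one, they are equal. ∎

**Proposition 4.4.** *In the situation of Proposition 4.2, for all large $n$ the group $\Gamma_n$ contains a conjugate of $\Gamma_\infty$ by an isometry of $\mathbb H^3$.*

*Proof.* Let $\rho_n:\Gamma_\infty\to\Gamma_n$ be as in (2.2). If $g\in\Gamma_\infty$ is loxodromic, then $\ell(\rho_n(g))\to\ell(g)$. For large $n$ these lengths lie in a bounded, hence finite, subset of $S$. So $\ell(\rho_n(g))=\ell(g)$ for all $n$ beyond a threshold which depends on $g$. We must make the threshold uniform.

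For each loxodromic $g\in\Gamma_\infty$, consider the function
$$P_g(\rho)=\det\big(e^{\ell(g)}I-\rho(g)\big)$$
on $\operatorname{Hom}(\Gamma_\infty,\mathrm{SO}^+(3,1))$. It is a polynomial in the matrix entries of the images of a fixed finite generating set. Since $e^{\ell(g)}>1$, it vanishes exactly when $\ell(\rho(g))=\ell(g)$.

By the Hilbert basis theorem, finitely many of the $P_g$ generate the same ideal as all of them. For large $n$ these finitely many vanish at $\rho_n$. Hence $\ell(\rho_n(g))=\ell(g)$ for every loxodromic $g$.

For large $n$ the image of $\rho_n$ is nonelementary, since it contains two loxodromic elements with no common fixed point. Lemma 4.3 now applies. ∎

## 5. Proof of the main theorem

All of our results follow from the next statement.

**Theorem 5.1.** *Every controlled sequence has a subsequence whose terms are mutually isometric.*

*Proof.* Let $\delta$ be the exponent. By Propositions 4.2 and 4.4, we may pass to a subsequence and conjugate so that every $\Gamma_n$ contains one fixed nonelementary geometrically finite group $\Gamma_\infty$, with
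$$\delta(\Gamma_\infty)\ge\delta\ge\delta(\Gamma_n).$$
By Theorem 2.2(2), $\Gamma_\infty$ and $\Gamma_n$ have the same limit set. By $(*)$, the index of $\Gamma_\infty$ in $\Gamma_n$ is finite. It equals $\chi(\mathbb H^3/\Gamma_\infty)/\chi(N_n)$, so it is at most $d=|\chi(\mathbb H^3/\Gamma_\infty)|$.

The intersection of the conjugates of $\Gamma_\infty$ in $\Gamma_n$ is normal in $\Gamma_n$, and has index at most $d!$ in $\Gamma_\infty$. A finitely generated group has only finitely many subgroups of bounded index. So we may assume that this intersection is a group $\Theta$ independent of $n$.

The normalizer of $\Theta$ in $\mathrm{PSL}(2,\mathbb C)$ is discrete, because $\Theta$ is nonelementary, and it has the same limit set as $\Theta$. By $(*)$ it contains $\Theta$ with finite index. Each $\Gamma_n$ lies between $\Theta$ and its normalizer, so only finitely many groups occur. ∎

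**Proof of Theorem 1.1.** Suppose that $N'$ has the same resonances as $N$. By Theorem 2.4, the atomic measure $\mu_N-\mu_{N'}$ is a smooth function, so it vanishes. We also have $\mu_N=\mu_{N'}$ if the two manifolds have the same complex length spectrum or the same zeta function.

By Theorem 5.1, it therefore suffices to show that any sequence $\{N_n\}$ of convex cocompact manifolds with $\mu_{N_n}=\mu_N$ is controlled.

These manifolds all have zeta function $Z_N$, so (2.4) bounds $|\chi(N_n)|$. The lengths of their closed geodesics form the support $S$ of $\mu_N$, which has finitely many points in each bounded interval.

Let $\epsilon=\min S$. For each $\gamma\in\mathcal P(N_n)$ and $j\ge1$ we have
$$1-e^{-\epsilon}\le|1-e^{-j\lambda(\gamma)}|\le2.$$
A primitive geodesic $\gamma$ has at most $L/\ell(\gamma)$ iterates of length at most $L$. Hence
$$\frac\epsilon4\,\pi_{N_n}(L)\le\mu_N\big((0,L]\big)\le\frac{L}{(1-e^{-\epsilon})^2}\,\pi_{N_n}(L).$$
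The same inequalities hold for $N$. By Theorem 2.2(1), $\mu_N((0,L])$ has exponential growth rate $\delta(N)$, and $\delta(N_n)=\delta(N)$ for all $n$. The sequence is thus controlled with exponent $\delta(N)$ and
$$p(L)=(1-e^{-\epsilon})^2\,\mu_N\big((0,L]\big)/L.\qquad∎$$

**Proof of Theorem 1.2.** Suppose that the second assertion fails. Then we can choose pairwise non-isometric manifolds $N_n$, with $|\chi(N_n)|\le\chi_0$ and $\delta(N_n)\le\delta(N)$, whose length spectra agree with that of $N$ on $(0,n]$.

Let $S$ be the set of lengths of all closed geodesics of $N$, and let $p=\pi_N$. By Theorem 2.2(1) the sequence is controlled with exponent $\delta(N)$. This contradicts Theorem 5.1.

The first assertion follows from the second, since the length spectrum determines the critical exponent. ∎

**Proof of Corollary 1.3.** Let $N'$ be convex cocompact with the same length spectrum as $N$. Choose a length-preserving bijection between $\mathcal P(N)$ and $\mathcal P(N')$. In both manifolds
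$$|1-e^{-j\lambda(\gamma)}|^{-2}=1+O\big(e^{-j\ell(\gamma)}\big),$$
with a constant which depends only on the shortest length.

Subtract the two series (2.3) term by term. The resulting series for $\log(Z_N/Z_{N'})$ is dominated by a multiple of
$$\sum_{\gamma\in\mathcal P(N)}\sum_{j\ge1}e^{-(\operatorname{Re}s+1)j\ell(\gamma)},$$
so it converges absolutely for $\operatorname{Re}s>\delta(N)-1$. Thus $Z_N/Z_{N'}$ is holomorphic and nowhere zero on this half-plane, which contains $0$ because $\delta(N)<1$.

By (2.4),
$$|\chi(N')|\le\operatorname{ord}_{s=0}Z_{N'}=\operatorname{ord}_{s=0}Z_N.$$
The corollary now follows from Theorem 1.2. ∎
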